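\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate,hyperref}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SDiff}{SDiff}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Euler flows with unique trajectories]{H\"older continuous Euler flows with unique trajectories and prescribed endpoints}
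\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\alpha<\frac17$ we construct $C^\alpha$ weak solutions of the incompressible Euler equations on $\TT^3$ that have exactly one particle trajectory through each point, and whose flow is conjugate to that of a prescribed smooth field. This solves the two-point problem of ideal hydrodynamics in the H\"older class: every volume-preserving diffeomorphism isotopic to the identity is the time-one map of an Euler flow. It also shows that an Euler flow can dissipate kinetic energy with no spontaneous stochasticity and no anomalous dissipation of passive scalars. The proof is a convex integration scheme by conjugation. Its building blocks are vortex tubes that twist and untwist the fluid but cannot carry it anywhere.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An ideal fluid on $\TT^3:=(\RR/\ZZ)^3$ can be described by its velocity, which solves the Euler equations
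\begin{equation}\label{Euler}
\partial_tv+\Div(v\otimes v)+\nabla p=0\,,\qquad \Div v=0\,,
\end{equation}
or by the paths of its particles,
\begin{equation}\label{ODE}
\dot\gamma(t)=v(t,\gamma(t))\,.
\end{equation}
If $v$ is smooth, these paths define a curve $X_t$ of volume-preserving diffeomorphisms, which Arnold identified as a geodesic~\cite{Arnold}. If $v$ is only H\"older continuous, as in Onsager's theory of turbulence, solutions of~\eqref{ODE} exist but there is no reason for them to be unique. This paper concerns two questions for which this difference matters.

The first is the \emph{two-point problem}: given a volume-preserving diffeomorphism $g$ isotopic to the identity, is there an Euler flow with $X_1=g$? Ebin and Marsden~\cite{EM} proved that there is one when $g$ is close to the identity in a high Sobolev norm. For general $g$, Shnirelman~\cite{Shn} showed that in three dimensions a shortest path need not exist. Brenier's generalized flows~\cite{Brenier} restore the existence of minimizers, but they allow each particle to split into a cloud. The problem is open for regular flows even on surfaces~\cite{KMS}. For H\"older solutions, the question only has an unambiguous meaning if the velocity determines the map $X_1$.

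The second question is whether the dissipation of energy forces trajectories to be nonunique. The persistence of randomness in~\eqref{ODE} when an added noise is switched off is known as \emph{spontaneous stochasticity}~\cite{BGK}. It is necessary for the anomalous dissipation of advected scalars~\cite{DE}, and it accompanies the dissipation of energy in the Burgers equation~\cite{ED}. These results suggest that the same link could hold for the kinetic energy of an incompressible fluid. Dissipative $C^\alpha$ Euler flows exist for all $\alpha<\frac13$~\cite{Isett,BDSV}, and some H\"older Euler flows are known to dissipate passive scalars, hence to have nonunique trajectories~\cite{BSW}. To our knowledge, no continuous Euler flow with nonconstant energy was known to have unique trajectories.

We answer the first question in the affirmative in the H\"older class, and the second in the negative. Both answers come from one construction.

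\subsection{Main results}

A continuous field $v$ is a \emph{weak solution} of~\eqref{Euler} if it is divergence-free in the sense of distributions and $\iint (v\cdot\partial_t\psi+v\otimes v:\nabla\psi)=0$ for all smooth divergence-free $\psi$ with compact support in time. We use the classical notion of uniqueness for~\eqref{ODE}, with no exceptional set of particles.

\begin{definition*}
A \emph{trajectory} of a continuous field $v$ is a $C^1$ solution of~\eqref{ODE} on an interval. We say that $v$ has \emph{unique trajectories} if any two trajectories that agree at one time agree on their common interval. In this case the \emph{flow} $X_t(x)$ is the trajectory that passes through $x$ at time $0$.
\end{definition*}

\begin{theorem}\label{T.main}
Let $v_0\in C^\infty(\RR\times\TT^3,\RR^3)$ be a divergence-free field with bounded derivatives of all orders, whose spatial mean does not depend on time. There is a constant $E>0$, depending only on $v_0$, with the following property.

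Let $0<\alpha<\frac17$ and $\epsilon>0$. Let $e\in C^1(\RR)$ be bounded, with bounded derivative. Assume that $e(t)-\int|v_0(t)|^2$ is nonnegative for all $t$, and that it is at least $E$ at every time at which $\partial_tv_0+v_0\cdot\nabla v_0$ is not a gradient. Then there are a weak solution $v\in C^\alpha(\RR\times\TT^3,\RR^3)$ of~\eqref{Euler} and a continuous family $\Phi_t$ of volume-preserving homeomorphisms of $\TT^3$ such that:
\begin{enumerate}[(i)]
\item $\int|v(t)|^2=e(t)$ for all $t$, and $v(t)=v_0(t)$ whenever $e(t)=\int|v_0(t)|^2$.
\item $\Phi_t=\id$ for all $t\in\ZZ$. Moreover, $\norm{\Phi_t-\id}_{C^0}<\epsilon$ for all $t$, and the maps $\Phi_t^{\pm1}$ are uniformly bounded in $C^{1/2}$.
\item A curve $\gamma$ is a trajectory of $v$ if and only if $t\mapsto\Phi_t^{-1}(\gamma(t))$ is a trajectory of $v_0$. In particular, $v$ has unique trajectories and its flow is $X_t=\Phi_t\circ X_t^0$, where $X^0_t$ is the flow of $v_0$.
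\end{enumerate}
If $v_0$ and $e$ are $1$-periodic in time, so is $v$.
\end{theorem}

Let $\SDiff_0(\TT^3)$ be the group of diffeomorphisms that can be joined to the identity by a smooth path of volume-preserving diffeomorphisms. The mean displacement of $g\in\SDiff_0(\TT^3)$ is
\[
\mu(g):=\int_{[0,1]^3}(\tilde g(x)-x)\,dx\in\RR^3/\ZZ^3\,,
\]
where $\tilde g$ is any lift of $g$ to $\RR^3$.

\begin{theorem}\label{T.twopoint}
Let $0<\alpha<\frac17$ and $g\in\SDiff_0(\TT^3)$.
\begin{enumerate}[(i)]
\item There is a $1$-periodic weak solution $v\in C^\alpha(\RR\times\TT^3)$ with unique trajectories and constant energy such that $X_1=g$.
\item Let $u^0,u^1$ be smooth divergence-free fields on $\TT^3$. A weak solution $v\in C^\alpha([0,1]\times\TT^3)$ with unique trajectories and
\[
v(0)=u^0\,,\qquad v(1)=u^1\,,\qquad X_1=g
\]
exists if and only if $\int u^0=\int u^1$ and this vector equals $\mu(g)$ modulo $\ZZ^3$.
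\end{enumerate}
\end{theorem}

The next result applies, in particular, to strictly decreasing energy profiles.

\begin{theorem}\label{T.dissipation}
Let $0<\alpha<\frac17$ and let $e\in C^1([0,T])$ be positive. There is a weak solution $v\in C^\alpha([0,T]\times\TT^3)$ with unique trajectories and $\int|v(t)|^2=e(t)$. If $v^\nu$ are continuous divergence-free fields that converge uniformly to $v$ as $\nu\to0$ (for instance, $v^\nu=v$), then:
\begin{enumerate}[(i)]
\item The solutions of $dZ=v^\nu(t,Z)\,dt+\sqrt{2\nu}\,dW$, $Z(0)=x$, converge in probability to $X_t(x)$, uniformly on $[0,T]$.
\item For every $\theta_0\in L^2(\TT^3)$, the solutions of $\partial_t\theta^\nu+v^\nu\cdot\nabla\theta^\nu=\nu\Delta\theta^\nu$ with datum $\theta_0$ satisfy
\[
\theta^\nu(t)\to\theta_0\circ X_t^{-1}\ \text{ in }L^2\,,\qquad \nu\int_0^T\!\!\int_{\TT^3}|\nabla\theta^\nu|^2\to0\,.
\]
\item For bounded $\theta_0$, the only bounded weak solution of $\partial_t\theta+\Div(\theta v)=0$ with datum $\theta_0$ is $\theta_0\circ X_t^{-1}$.
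\end{enumerate}
\end{theorem}

The choice $v_0=0$ shows how little the energy says about the particles. The energy can then be any admissible nonnegative function, while no particle ever moves farther than $\epsilon$ from its initial position and all of them return to it at integer times.

These theorems have limits that should be stated. They say nothing about the two-point problem for smooth solutions, and our geodesics are not claimed to be shortest. We do not know what happens for $\frac17\le\alpha<\frac13$ or in two dimensions. Finally, we prescribe the total energy only. We do not claim that the solutions satisfy the local energy inequality, or that they are limits of Leray solutions.

\subsection{Strategy of the proof and overview of existing results}

The starting point is an idea of Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas~\cite{EPP}. To construct steady Euler flows of prescribed topology, they ran a convex integration scheme in which each iterate is the pushforward of the previous one by a rapidly oscillating volume-preserving diffeomorphism. The procedure is reminiscent of approximation by conjugation in dynamics~\cite{AK}. The same authors gave a time-dependent version for ideal MHD in~\cite{EPP2}, and Giardi and Sz\'ekelyhidi~\cite{GS1,GS2} have developed this point of view up to the Onsager exponent. We apply the idea to the spacetime field $\partial_t+v\cdot\nabla$, with diffeomorphisms that equal the identity at integer times.

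Conjugation provides one flow of the limit field, but it does not exclude other trajectories. In~\cite{EPP} the flow is shown to be unique among volume-preserving flows with high H\"older regularity, and the possibility of further trajectories is explicitly left open. In a different direction, there are non-conservative Euler flows with Sobolev regularity~\cite{CL,BCK}, which have a flow defined almost everywhere by the theory of DiPerna and Lions~\cite{DL}. They are built from concentrated perturbations of growing amplitude, and that theory does not control every trajectory of a continuous field.

Two difficulties have to be overcome:
\begin{enumerate}
\item The streamlines of plane waves and of Mikado flows~\cite{DS} are unbounded lines. A particle guided by the finer scales could follow them and drift at the full speed of the perturbation.
\item The Lipschitz constant of the $q$-th flow must stay polynomial in the $q$-th frequency. The general bound is exponential.
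\end{enumerate}
We deal with the first by using straight vortex tubes with no axial velocity. All their streamlines are small circles, and yet in three dimensions their mean stress is anisotropic. We deal with the second by making each tube undo its own twist exactly. The main new step is a shadowing property, obtained by collapsing each tube onto its axis.

The remaining tools are standard in convex integration for the Euler equations~\cite{DLS}. We transport the perturbation by the coarse flow and keep track of material derivatives as in~\cite{BDIS}. The idea of shifting the tubes of neighboring spacetime cells to keep them apart is taken from De Lellis and Kwon~\cite{DK}.

Section~\ref{S.overview} states the inductive step, and Section~\ref{S.construction} contains the construction. The estimates occupy Sections~\ref{S.diffeo}--\ref{S.stress} and are assembled in Section~\ref{S.step}. The theorems are proved in Sections~\ref{S.main} and~\ref{S.appl}. Auxiliary facts are collected in the Appendix.

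\section{Overview of the convex integration scheme}\label{S.overview}

We begin with an informal account, which is not used in the proofs. The new velocity is defined from a family $\phi_{q+1}(t,\cdot)$ of volume-preserving diffeomorphisms by
\begin{equation}\label{conj}
v_{q+1}(t,\phi_{q+1}(t,x))=\partial_t\phi_{q+1}(t,x)+\nabla\phi_{q+1}(t,x)\,v_q(t,x)\,.
\end{equation}
Thus $\Phi_q:=\phi_q\circ\dots\circ\phi_1$ maps trajectories of $v_0$ to trajectories of $v_q$. Here and below, maps are composed and inverted at fixed time.

The increment $v_{q+1}-v_q$ consists of vortex tubes with velocity $\delta_{q+1}^{1/2}$ and radius $\lambda_{q+1}^{-1}$. A tube that lives for a time $\tau$ turns through an angle $S=\delta_{q+1}^{1/2}\lambda_{q+1}\tau$. Switching it on and off creates a stress of size $\delta_{q+1}/S$, which must be less than $\delta_{q+2}$. So $S\approx\delta_{q+1}/\delta_{q+2}$, and the Lipschitz constant of $\Phi_q^{-1}$ is about $\delta_{q+1}^{-1}$.

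If $\gamma$ is a trajectory of the limit field $v$, then $\Phi_q^{-1}(\gamma)$ solves the equation of $v_0$ with the error $\nabla\Phi_q^{-1}(v-v_q)$. This is of size $\delta_{q+1}^{-1/2}$, so it diverges. However, a tube can displace a particle only by its diameter during its lifetime. The effective drift is therefore $(\lambda_{q+1}\tau)^{-1}\approx\delta_{q+2}\delta_{q+1}^{-1/2}$, which is much less than $\delta_{q+1}^{1/2}$. The effective error tends to zero if $\delta_{q+2}\ll\delta_{q+1}^{3/2}$.

With $\lambda_{q+1}=\lambda_q^b$ and $\delta_q\approx\lambda_q^{-2\beta}$, this means $b>\frac32$. On the other hand, the deformation of the tubes by $v_q$ is acceptable if $\beta(4b+1)<1$. These two conditions give the exponent $\frac17$.

\subsection{Inductive hypotheses}

We write $\norm{\cdot}_0$ for the supremum norm in spacetime, $\nabla$ for spatial derivatives and $D=(\partial_t,\nabla)$. For a matrix field, $(\Div B)^i:=\partial_lB^{il}$.

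\begin{definition}
A \emph{subsolution} is a smooth triple $(v,p,R)$ on $\RR\times\TT^3$, with $R$ symmetric and traceless, such that
\[
\partial_tv+\Div(v\otimes v)+\nabla p=\Div R\,,\qquad\Div v=0\,.
\]
For $\eta\ge0$, an \emph{$\eta$-trajectory} of $v$ is a $C^1$ curve with $|\dot\gamma(t)-v(t,\gamma(t))|\le\eta$.
\end{definition}

Let $v_0$ and $e$ be as in Theorem~\ref{T.main}. Let $R_0$ be the result of applying the operator $\cR$ of Lemma~\ref{L.antidiv} to the divergence-free part of $\partial_tv_0+v_0\cdot\nabla v_0$, which has zero mean. Then $(v_0,p_0,R_0)$ is a subsolution for some $p_0$, and $R_0(t)=0$ whenever $\partial_tv_0+v_0\cdot\nabla v_0$ is a gradient at time $t$. The energy gap of the $q$-th iterate is
\[
H_q(t):=e(t)-\int|v_q(t)|^2\,.
\]
With $c_0$ as in Lemma~\ref{L.geom}, we set
\[
E:=1+6\norm{R_0}_0/c_0\,,\qquad\delta_1:=\max\{2E,\sup H_0\}\,,\qquad\kappa:=E/\delta_1\le\tfrac12\,.
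\]

Fix $\beta\in(\alpha,\frac17)$, then $b\in(\frac32,2)$ with $\beta(4b+1)<1$, and then $\sigma>0$ with
\begin{equation}\label{exponents}
4\sigma\le(b-1)\big(1-\beta(4b+1)\big)\,,\qquad 4\sigma<\beta b(2b-3)\,.
\end{equation}
For a large number $\lambda_0$, let
\[
\lambda_q:=\lambda_0^{b^q}\,,\qquad\delta_q:=\delta_1(\lambda_1/\lambda_q)^{2\beta}\,.
\]
We always take $\lambda_0$ so large that $\delta_{q+1}\le\kappa\delta_q/2$ for all $q$. The inductive hypotheses involve an absolute constant $C_0$ and a constant $M\ge1$:
\begin{gather}
\norm{v_q}_0\le\norm{v_0}_0+C_0\textstyle\sum_{i=1}^q\delta_i^{1/2}\,,\label{H1}\\
\norm{D^Nv_q}_0\le M\delta_q^{1/2}\lambda_q^N\quad(1\le N\le32)\,,\qquad\norm{(\partial_t+v_q\cdot\nabla)v_q}_0\le M\delta_q\lambda_q\,,\label{H2}\\
\norm{R_q}_0\le\tfrac16c_0\kappa\delta_{q+1}\,,\qquad\norm{\nabla R_q}_0\le\delta_{q+1}\lambda_q\,,\label{H3}\\
\norm{(\partial_t+v_q\cdot\nabla)R_q}_0\le\delta_{q+1}\delta_q^{1/2}\lambda_q\,,\label{H4}\\
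0\le H_q\le\delta_{q+1}\,,\qquad R_q(t)=0\ \text{ whenever }H_q(t)<\kappa\delta_{q+1}\,.\label{H5}
\end{gather}
They hold for $q=0$ if $\lambda_0$ is large.

\begin{proposition}\label{P.step}
There are constants $C_0,M,C$, independent of $q$ and $\lambda_0$, such that the following holds for all sufficiently large $\lambda_0$. Let $(v_q,p_q,R_q)$ be a subsolution satisfying \eqref{H1}--\eqref{H5}. Then there are a subsolution $(v_{q+1},p_{q+1},R_{q+1})$ satisfying these hypotheses for $q+1$ and a smooth family $\phi_{q+1}$ of volume-preserving diffeomorphisms such that \eqref{conj} holds and:
\begin{enumerate}[(a)]
\item $\norm{v_{q+1}-v_q}_0\le C_0\delta_{q+1}^{1/2}$, and $v_{q+1}(t)=v_q(t)$ whenever $H_q(t)=0$.
\item $\phi_{q+1}(t,\cdot)=\id$ for $t\in\ZZ$, and
\[
\|\phi_{q+1}^{\pm1}-\id\|_0\le C\lambda_{q+1}^{-1}\,,\qquad\|\nabla\phi_{q+1}^{\pm1}\|_0\le\lambda_q^{2\sigma}\delta_{q+1}/\delta_{q+2}\,.
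\]
\item Every $\eta$-trajectory of $v_{q+1}$ is within uniform distance $C\lambda_{q+1}^{-1}$ of an $\eta'$-trajectory of $v_q$, where $\eta':=C(\eta+\delta_{q+2}\delta_{q+1}^{-1/2})$.
\end{enumerate}
If $v_q$, $R_q$ and $e$ are $1$-periodic in time, so are $v_{q+1}$ and $R_{q+1}$.
\end{proposition}

\section{Construction of the diffeomorphism and the new subsolution}\label{S.construction}

Until the end of Section~\ref{S.step} we fix $q$ and write $v,p,R,H,\phi$ for $v_q,p_q,R_q,H_q,\phi_{q+1}$. The implicit constants in $\lesssim$ and $O(\cdot)$ may depend on $v_0,e,\beta,b,\sigma$ and on the number of derivatives, but not on $q$, $M$ or $\lambda_0$. The parameter $\lambda_0$ is chosen last. We set
\begin{gather*}
\lambda:=\lambda_{q+1}\,,\qquad a:=\delta_{q+1}^{1/2}\,,\qquad G:=M\delta_q^{1/2}\lambda_q\,,\\
S:=\lambda_q^\sigma\frac{\delta_{q+1}}{\delta_{q+2}}\,,\qquad\tau:=\Big\lceil\frac{a\lambda}S\Big\rceil^{-1}\,,\qquad L:=\Big\lceil\frac\lambda S\Big\rceil^{-1}\,.
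\end{gather*}

\begin{lemma}\label{L.param}
If $\lambda_0$ is large, then $G\ge1$, $\norm{e'}_0\le a^2G$, and
\begin{equation}\label{param}
G\tau S\le\lambda_q^{-\sigma}\,,\qquad\frac{\delta_q^{1/2}}{a}\le S\le\Big(\frac\lambda{\lambda_q}\Big)^{1/2}\,,\qquad\frac1\lambda\le\frac{a^2}S=\delta_{q+2}\lambda_q^{-\sigma}\,.
\end{equation}
Moreover, $\tau,L\le\frac1{100}$, and they are within a factor $2$ of $S/(a\lambda)$ and $S/\lambda$, respectively.
\end{lemma}

\begin{proof}
We have $S=\lambda_q^{\sigma+2\beta b(b-1)}$ and $G/(a\lambda)=M\lambda_q^{-(1-\beta)(b-1)}$. The first condition in~\eqref{exponents} gives $S^2\le\lambda_q^{(1-\beta)(b-1)-2\sigma}$. Hence $S^2\le\lambda/\lambda_q$ and $G\tau S\le GS^2/(a\lambda)\le M\lambda_q^{-2\sigma}$. The other bounds follow from
\begin{gather*}
\delta_q^{1/2}/a=\lambda_q^{\beta(b-1)}\,,\qquad G\ge\lambda_q^{1-\beta}\,,\\
a^2G\ge\lambda_q^{1-\beta(2b+1)}\,,\qquad a^2/S\ge\lambda^{-2\beta b-\sigma}\,,
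\end{gather*}
together with $2\beta b<\frac12$ and $\sigma\le\frac14$.
\end{proof}

Since $a\lesssim1$, we also have $G\le\tau^{-1}\lesssim a\lambda\lesssim\lambda$ and $L^{-1}\lesssim\lambda$.

\subsection{The building blocks}

Let $\zeta_1,\dots,\zeta_6$ be the unit vectors in the directions $(1,\pm1,0)$, $(1,0,\pm1)$, $(0,1,\pm1)$, and let $\Pi_j:=\Id-\zeta_j\otimes\zeta_j$. The set $\cL_j:=\ZZ^3+\RR\zeta_j$ is a union of parallel lines at mutual distance at least $2^{-1/2}$. For $y\in\RR^3$ near $\cL_j$, let $d_j(y)$ be the vector from the closest point of $\cL_j$ to $y$.

Let $r<\frac1{10}$ be the absolute constant of Lemma~\ref{L.shifts} below. Take a nonzero function $h\in C_c^\infty([0,r))$ that is constant near $0$. Define $\ZZ^3$-periodic functions, equal to zero at distance $\ge r$ from $\cL_j$, by
\[
h_j:=h(|d_j|)\,,\qquad W_j:=\nabla h_j\times\zeta_j=\omega(|d_j|)\,\zeta_j\times d_j\,,\qquad P_j:=-\int_{|d_j|}^\infty\frac{h'(s)^2}s\,ds\,,
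\]
where $\omega(s):=-h'(s)/s$. The field $W_j$ is a periodic array of circular vortices, and $\Div(W_j\otimes W_j)+\nabla P_j=0$.

Let $\langle\cdot\rangle$ denote the mean over a period. We normalize $h$ so that $\langle|W_j|^2\rangle=2$. By radial symmetry, $\langle W_j\otimes W_j\rangle=\Pi_j$. Therefore
\begin{equation}\label{Q}
Q_j:=W_j\otimes W_j-\Pi_j+(P_j-\langle P_j\rangle)\Id
\end{equation}
has zero mean and zero divergence. It follows that $Q_j^{il}=\partial_m\Omega_j^{ilm}$, where
\[
\Omega_j^{ilm}:=\Delta^{-1}(\partial_mQ_j^{il}-\partial_lQ_j^{im})
\]
is smooth, periodic and antisymmetric in $(l,m)$.

\subsection{Definition of the diffeomorphism}

Let $\bar v$ be the spacetime mollification of $v$ at scale $\lambda^{-1}$, with a smooth compactly supported kernel whose moments of orders $1,\dots,31$ vanish. By \eqref{H1} and~\eqref{H2}, $\norm{\bar v}_0\lesssim1$ and
\begin{equation}\label{moll}
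\begin{aligned}
\norm{D^{N+1}\bar v}_0&\lesssim G\lambda^N&&(N\ge0)\,,\\
\norm{D^N(v-\bar v)}_0&\lesssim M\delta_q^{1/2}(\lambda_q/\lambda)^{32}\lambda^N&&(0\le N\le32)\,.
\end{aligned}
\end{equation}
We write $D_t:=\partial_t+\bar v\cdot\nabla$. For $k\in\ZZ$, let $Y_k(t,\cdot)$ be the flow of $\bar v$ that equals the identity at $t=k\tau$, and let $\Psi_k(t,\cdot)$ be its inverse. We use them only for $|t-k\tau|\le4\tau$, where Gr\"onwall's inequality gives
\begin{equation}\label{nearid}
|\nabla Y_k-\Id|+|\nabla\Psi_k-\Id|\lesssim G\tau\,.
\end{equation}

The tubes are indexed by triples $I=(k,n,j)$ with $k\in\ZZ$, $n\in(L\ZZ/\ZZ)^3$ and $1\le j\le6$. Let $K_n$ be the cube $|z-n|_\infty\le3L$, which we identify with a subset of $\RR^3$. Given a shift $y_I\in[0,1)^3$ and a point $z\in K_n$, we write
\[
y:=\lambda(z-n)+y_I\,,\qquad d:=d_j(y)\,,\qquad z^*:=z-d/\lambda\,.
\]
Thus $z^*$ is the orthogonal projection of $z$ onto the nearest axis. The tubes of index $I$, at rest and in motion, are
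\begin{align*}
\cT_I&:=\{z\in K_n:\dist(y,\cL_j)\le2r,\ |z^*-n|_\infty\le2L\}\,,\\
\widehat\cT_I&:=\{(t,Y_k(t,z)):|t-k\tau|\le2\tau,\ z\in\cT_I\}\,.
\end{align*}

\begin{lemma}\label{L.shifts}
There is an absolute constant $r>0$ such that, for large $\lambda_0$, the shifts can be chosen so that the sets $\widehat\cT_I$ are pairwise disjoint. If $v$ is $1$-periodic in time, they can be chosen $\tau^{-1}$-periodic in $k$.
\end{lemma}

\begin{proof}
Let $I\ne I'=(k',n',j')$ and $Z:=Y_k(k'\tau,\cdot)$. Call $I$ and $I'$ neighbors if $|k-k'|\le4$ and $Z(K_n)$ meets $K_{n'}$. This relation is symmetric. By~\eqref{nearid}, each index has at most $N_*$ neighbors, where $N_*$ is an absolute constant.

If $\widehat\cT_I$ meets $\widehat\cT_{I'}$, then $I$ and $I'$ are neighbors and there is $z\in\cT_I$ with $z':=Z(z)\in\cT_{I'}$. Since $z'=Z(n)+(z-n)+O(G\tau L)$, the rescaled coordinates of $z$ and $z'$ satisfy
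\[
y'-y=y_{I'}-y_I+\lambda(Z(n)-n')+O(G\tau S)\,.
\]
By~\eqref{param}, the last term is less than $r$ for large $\lambda_0$. Hence $y_I$ is within distance $5r$ of
\[
y_{I'}+\lambda(Z(n)-n')+\ZZ^3+\RR\zeta_j+\RR\zeta_{j'}\,.
\]
This set lies in a translate of $\{x:m\cdot x\in\ZZ\}$, where $m$ belongs to a fixed finite list of nonzero integer vectors. For given $y_{I'}$, the excluded values of $y_I$ thus have measure at most $C_*r$, with $C_*$ absolute.

Take $r<\min\{\frac1{10},(C_*N_*)^{-1}\}$, enumerate the indices and choose the shifts one at a time. In the periodic case, do the same with $k$ taken modulo $\tau^{-1}$.
\end{proof}

We next fix the amplitudes. Let
\[
\rho_k:=\tfrac13\big(H(k\tau)-\tfrac34\delta_{q+2}\big)_+\le a^2\,.
\]
If $R(k\tau,\cdot)\ne0$, then \eqref{H5} gives $\rho_k\ge\kappa\delta_{q+1}/6$. So \eqref{H3} shows that $|R(k\tau,n)|\le c_0\rho_k$ in all cases. By Lemma~\ref{L.geom}, there are constants $c_I\in[0,a]$ with
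\begin{equation}\label{amplitudes}
\sum_{j=1}^6c_I^2\,\Pi_j=\rho_k\Id-R(k\tau,n)\,,\qquad2\sum_{j=1}^6c_I^2=3\rho_k\,.
\end{equation}
The second identity is the trace of the first. It shows that $c_I=0$ if $\rho_k=0$.

Take $\chi\in C_c^\infty((-1,1)^3)$ with $\sum_{m\in\ZZ^3}\chi(\cdot-m)^2=1$, and let $\chi_n(z):=\chi((z-n)/L)$. Let $f=F'$ be the time profile of Lemma~\ref{L.profile}, and let $f_k(t):=f(t/\tau-k)$. On $\cT_I$ we define
\[
\psi_I:=\lambda^{-1}c_If_k(t)\,\chi_n(z^*)\,h_j(y)\,,\qquad V_I:=\curl(\psi_I\zeta_j)=c_If_k(t)\,\chi_n(z^*)\,W_j(y)\,,
\]
and we extend them by zero. The last equality holds because the gradient of $\chi_n(z^*)$ is parallel to $\zeta_j$.

The field $V_I$ preserves $z^*$ and $|d|$, so its flow is explicit. It is the twist
\[
T_I(t,z):=z^*+\lambda^{-1}\operatorname{Rot}_j(\Theta_I)\,d\,,\qquad\Theta_I:=c_I\lambda\tau\,F(t/\tau-k)\,\chi_n(z^*)\,\omega(|d|)\,,
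\]
where $\operatorname{Rot}_j(\Theta)$ is the rotation of angle $\Theta$ about $\zeta_j$. The map $T_I$ preserves volume and the set $\cT_I$. Its inverse is obtained by changing the sign of $\Theta_I$. We define
\[
\phi:=Y_k\circ T_I\circ\Psi_k\ \text{ on }\widehat\cT_I\,,\qquad\phi:=\id\ \text{ elsewhere}\,.
\]
By Lemma~\ref{L.shifts}, this is a smooth family of volume-preserving diffeomorphisms. Since $F$ vanishes on $\ZZ$, we have $\phi(t,\cdot)=\id$ for all $t\in\tau\ZZ$, and in particular for $t\in\ZZ$.

\subsection{The new velocity field}

We define $v_{q+1}$ by~\eqref{conj}. The map $\phi$ sends the trajectory $Y_k(t,z)$ of $\bar v$ to the curve $Y_k(t,T_I(t,z))$. Differentiating this curve in time, we obtain
\begin{equation}\label{decomp}
v_{q+1}=\bar v+w+v_c\,,
\end{equation}
where
\[
w:=\sum_Iw_I\,,\qquad w_I:=(\nabla\Psi_k)^{-1}V_I(t,\Psi_k)\,,\qquad v_c:=\big(\nabla\phi\,(v-\bar v)\big)\circ\phi^{-1}\,.
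\]
The fields $w_I$ have disjoint supports. Both $w_I$ and $v_c$ are pushforwards of divergence-free fields by volume-preserving maps, so $\Div v_{q+1}=0$.

The usual formulas for the pushforward of a curl and for its time derivative give
\begin{equation}\label{potentials}
w=\curl U\,,\qquad D_tw-w\cdot\nabla\bar v=\curl U'\,,
\end{equation}
where
\[
U:=\sum_I\psi_I(t,\Psi_k)(\nabla\Psi_k)^T\zeta_j\,,\qquad U':=\sum_I(\partial_t\psi_I)(t,\Psi_k)(\nabla\Psi_k)^T\zeta_j\,.
\]

\subsection{The equation for the new Reynolds stress}

It follows from~\eqref{decomp} that
\begin{multline}\label{neweq}
\partial_tv_{q+1}+\Div(v_{q+1}\otimes v_{q+1})+\nabla p\\
=\partial_tw+\Div(\bar v\otimes w+w\otimes\bar v+w\otimes w+R)+\mathcal F\,,
\end{multline}
with
\begin{multline*}
\mathcal F:=\partial_t\big(v_c-(v-\bar v)\big)\\
+\Div\big(v_{q+1}\otimes v_{q+1}-(\bar v+w)\otimes(\bar v+w)-v\otimes v+\bar v\otimes\bar v\big)\,.
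\end{multline*}
The field $\mathcal F$ has zero spatial mean. Indeed, $\phi-\id$ is periodic and $v-\bar v$ is divergence-free, so
\[
\int v_c-\int(v-\bar v)=\int(v-\bar v)\cdot\nabla(\phi-\id)=0\,.
\]
In Section~\ref{S.stress} we write the right-hand side of~\eqref{neweq} as $\Div R_{q+1}$ plus a gradient.

\section{Estimates on the diffeomorphism}\label{S.diffeo}

For a function $u$ on spacetime and $K>0$, we write $u=\cO(K)$ if
\[
\norm{D^Nu}_0\lesssim K\lambda^N\,,\qquad\norm{D^ND_tu}_0\lesssim K\lambda^N\,a\lambda\qquad\text{for all }N\ge0\,.
\]
Only finitely many values of $N$ are ever used. Clearly $\cO(K)\,\cO(K')=\cO(KK')$. In all our sums over $I$, a bounded number of terms is nonzero near each point, so such sums preserve these classes.

\begin{lemma}\label{L.flows}
We have $\norm{D^ND_t\bar v}_0\lesssim\lambda^Na/\tau$ and $\nabla\bar v=\cO(1/\tau)$. For $|t-k\tau|\le4\tau$,
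\[
(\nabla\Psi_k)^{\pm1}-\Id=\cO(1/S)\,,\qquad|D^{N+1}\Psi_k|+|D^{N+1}Y_k|\lesssim\lambda^N\,.
\]
If $|\partial_t^i\nabla^Nu(t,z)|\lesssim K\tau^{-i}\lambda^N$ for all $i,N\ge0$, then $u(t,\Psi_k)=\cO(K)$ on this time interval.
\end{lemma}

\begin{proof}
The field $D_t\bar v$ is the sum of the mollification of $(\partial_t+v\cdot\nabla)v$ and a commutator. By \eqref{H2}, Lemma~\ref{L.standard} and~\eqref{param},
\[
\norm{D^ND_t\bar v}_0\lesssim\lambda^N(\delta_q^{1/2}G+G^2/\lambda)\lesssim\lambda^Na/\tau\,.
\]
Since $D_t\nabla\bar v=\nabla D_t\bar v-(\nabla\bar v)^2$, this bound and~\eqref{moll} give $\nabla\bar v=\cO(1/\tau)$.

Lemma~\ref{L.standard} and~\eqref{moll} yield $|\nabla^N(\nabla\Psi_k-\Id)|\lesssim G\tau\lambda^N$. We also have
\[
\partial_t\Psi_k=-\nabla\Psi_k\,\bar v\,,\qquad D_t\nabla\Psi_k=-\nabla\Psi_k\nabla\bar v\,.
\]
Using $G\lesssim G\tau\lambda$ and induction on the number of time derivatives, we get
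\[
|D^N(\nabla\Psi_k-\Id)|\lesssim G\tau\lambda^N\,,\qquad|D^ND_t\nabla\Psi_k|\lesssim G\lambda^N\,,\qquad|D^{N+1}\Psi_k|\lesssim\lambda^N\,.
\]
Since $G\tau\le1/S$ and $G\le a\lambda/S$, the claims about $\Psi_k$ follow. The bound for $Y_k$ is the inverse function theorem, applied after dilating spacetime by $\lambda$. The last claim follows from the chain rule and $D_t[u(t,\Psi_k)]=(\partial_tu)(t,\Psi_k)$.
\end{proof}

\begin{lemma}\label{L.phi}
We have $\norm{\phi^{\pm1}-\id}_0\lesssim\lambda^{-1}$ and $\norm{D^N\phi^{\pm1}}_0\lesssim S^N\lambda^{N-1}$ for $N\ge1$.
\end{lemma}

\begin{proof}
On each tube, $z^*$ and $d$ are affine functions of $z$. Since $c_I\lambda\tau\le S$, we have $|D^N\Theta_I|\lesssim S\lambda^N$. As
\[
T_I^{\pm1}-\id=\lambda^{-1}(\operatorname{Rot}_j(\pm\Theta_I)-\Id)\,d\,,
\]
it follows that $|D^N(T_I^{\pm1}-\id)|\lesssim S^N\lambda^{N-1}$ for all $N\ge0$. By the chain rule and Lemma~\ref{L.flows}, composition with $Y_k$ and $\Psi_k$ preserves these bounds.
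\end{proof}

The next map is what makes trajectories unique. It does not see the perturbation $w$, and its Lipschitz constant does not involve $S$.

\begin{lemma}\label{L.collapse}
There is a smooth family of maps $\pi(t,x)=x-\xi(t,x)$ of $\TT^3$ such that
\[
\nabla\pi\,w=0\,,\qquad\norm\xi_0\lesssim\lambda^{-1}\,,\qquad\norm{\nabla\xi}_0\lesssim1\,,\qquad\norm{D_t\xi}_0\lesssim(\lambda\tau)^{-1}\,.
\]
\end{lemma}

\begin{proof}
Fix an even function $\vartheta\in C_c^\infty((-2,2))$ that equals $1$ on $[-1,1]$, and let
\[
\vartheta_I(t,z):=\vartheta(t/\tau-k)\,\vartheta(|d|/r)\prod_{i=1}^3\vartheta\big((z_i^*-n_i)/L\big)\,.
\]
Define $\xi$ on $\widehat\cT_I$ by
\[
\xi(t,Y_k(t,z)):=\vartheta_I(t,z)\,\big[Y_k(t,z)-Y_k(t,z^*)\big]\,,
\]
and let $\xi:=0$ elsewhere. This is well defined and smooth by Lemma~\ref{L.shifts}.

The bracket is $O(\lambda^{-1})$, its gradient is $O(1)$ and its time derivative at fixed $z$ is $O(G/\lambda)$. Since $|\nabla\vartheta_I|\lesssim\lambda$ and $|\partial_t\vartheta_I|\lesssim\tau^{-1}$, the three estimates follow.

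In a neighborhood of the support of $V_I$ we have $\vartheta_I=1$, so $\pi(t,Y_k(t,z))=Y_k(t,z^*)$ there. The derivative of $z^*$ along $V_I$ is zero because $V_I\perp\zeta_j$. Hence $\nabla\pi\,w_I=0$.
\end{proof}

\section{Estimates on the velocity}\label{S.velocity}

We first show that the mollification errors are negligible.

\begin{lemma}\label{L.vc}
For $0\le N\le32$, we have $\norm{D^Nv_c}_0+\norm{D^N(v-\bar v)}_0\lesssim\lambda^{N-4}$.
\end{lemma}

\begin{proof}
Since $\det\nabla\phi=1$, the matrix $(\nabla\phi)\circ\phi^{-1}$ is the adjugate of $\nabla\phi^{-1}$, whose entries are quadratic in those of $\nabla\phi^{-1}$. Lemma~\ref{L.phi} and~\eqref{moll} then bound both terms by a constant times
\[
M\delta_q^{1/2}(\lambda_q/\lambda)^{32}S^{N+2}\lambda^N\le M\delta_q^{1/2}(\lambda_q/\lambda)^{15}\lambda^N\,.
\]
Here we used $S^2\le\lambda/\lambda_q$. Now $\lambda_q/\lambda\le\lambda^{-1/3}$ because $b>\frac32$, and $M\delta_q^{1/2}\le M\delta_1^{1/2}\lambda^\beta\le\lambda$ for large $\lambda_0$.
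\end{proof}

Let $A_I:=c_If_k(t)\chi_n(\Psi_k)$. For a periodic function $u$ on $\RR^3$, let
\[
[u]_I:=u\big(\lambda(\Psi_k-n)+y_I\big)\,,
\]
which is defined near the support of $A_I$.

\begin{lemma}\label{L.w}
We have $w=\cO(a)$, $U=\cO(a/\lambda)$ and $U'=\cO(a^2/S)$. Moreover,
\begin{equation}\label{ww}
w\otimes w=\sum_IA_I^2\,[W_j\otimes W_j]_I+\cO(a^2/S)\,.
\end{equation}
\end{lemma}

\begin{proof}
The first three claims follow from Lemma~\ref{L.flows}, since $a/(\lambda\tau)\lesssim a^2/S$. On the tubes, the function $\chi_n(z^*)-\chi_n(z)$ is $O(1/(\lambda L))=O(1/S)$. For $N\ge1$, its derivatives of order $N$ are $O(L^{-N})=O(\lambda^N/S)$. Together with $(\nabla\Psi_k)^{-1}=\Id+\cO(1/S)$, this gives
\[
w_I=A_I[W_j]_I+\cO(a/S)\,.
\]
As the supports are disjoint, $w\otimes w=\sum_Iw_I\otimes w_I$, and~\eqref{ww} follows.
\end{proof}

\begin{lemma}\label{L.velocity}
The constants $C_0$ and $M$ can be chosen so that $\norm{v_{q+1}-v}_0\le C_0a$ and $v_{q+1}$ satisfies \eqref{H1} and~\eqref{H2}.
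\end{lemma}

\begin{proof}
By~\eqref{nearid}, $|w|\le2a\max_j\norm{W_j}_0$. In view of Lemma~\ref{L.vc}, we can take the absolute constant $C_0:=1+2\max_j\norm{W_j}_0$. For $1\le N\le32$,
\[
\norm{D^Nv_{q+1}}_0\lesssim G\lambda^{N-1}+a\lambda^N+\lambda^{N-4}\lesssim a\lambda^N\,.
\]
Likewise,
\[
(\partial_t+v_{q+1}\cdot\nabla)v_{q+1}=D_t\bar v+D_tw+D_tv_c+(w+v_c)\cdot\nabla v_{q+1}=O(a^2\lambda)\,.
\]
The implicit constants do not depend on $M$, so we take $M$ larger than all of them.
\end{proof}

\begin{lemma}\label{L.energy}
If $|t-k\tau|\le\tau$, then $|H(t)-H(k\tau)|\lesssim a^2/S$. For all $t$,
\[
H_{q+1}(t)=\min\{H(t),\tfrac34\delta_{q+2}\}+O(a^2/S)\,.
\]
\end{lemma}

\begin{proof}
Testing the equation of the subsolution with $v$ gives $H'=e'+2\int R:\nabla v$. This is $O(a^2G)$, so the first claim follows from $G\tau\le1/S$.

By \eqref{decomp}, \eqref{potentials} and Lemma~\ref{L.vc},
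\[
\int|v_{q+1}|^2-\int|v|^2=\int|w|^2+2\int U\cdot\curl\bar v+O(\lambda^{-4})=\int|w|^2+O(a^2/S)\,.
\]
We compute $\int|w|^2$ from the trace of~\eqref{ww}, changing variables to $z=\Psi_k$. The periodic function $|W_j|^2-2$ has zero mean, so it is the divergence of a periodic field. An integration by parts gives
\[
\int\chi_n(z)^2\,\big(|W_j(y)|^2-2\big)\,dz=O\big(L^3/(\lambda L)\big)\,.
\]
There are $L^{-3}$ values of $n$. Hence, by~\eqref{amplitudes},
\[
\int|w|^2=3\sum_kf_k(t)^2\rho_k+O(a^2/S)=\big(H(t)-\tfrac34\delta_{q+2}\big)_++O(a^2/S)\,,
\]
where the last step uses the first claim and $\sum_kf_k^2=1$.
\end{proof}

\section{Estimates on the Reynolds stress}\label{S.stress}

\begin{lemma}\label{L.B}
There are a matrix field $B=\cO(a^2/S)$, not necessarily symmetric, and a function $p'$ such that
\[
\partial_tw+\Div(\bar v\otimes w+w\otimes\bar v+w\otimes w)=\Div\Big(B+\sum_IA_I^2\Pi_j\Big)+\nabla p'\,.
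\]
Moreover, $B(t)=0$ if $\rho_k=0$ for all $k$ with $|t-k\tau|\le\tau$.
\end{lemma}

\begin{proof}
By~\eqref{potentials}, the terms that are linear in $w$ equal
\[
D_tw+w\cdot\nabla\bar v=\curl U'+2\,w\cdot\nabla\bar v\,.
\]
The field $\curl U'$ is the divergence of an antisymmetric matrix of class $\cO(a^2/S)$. Also $w\cdot\nabla\bar v^i=\Div(U\times\nabla\bar v^i)$, and $U\times\nabla\bar v^i=\cO(a/(\lambda\tau))=\cO(a^2/S)$.

By \eqref{ww} and~\eqref{Q}, the quadratic term is
\[
w\otimes w=\sum_IA_I^2\Pi_j-\sum_IA_I^2\,[P_j-\langle P_j\rangle]_I\,\Id+\sum_IA_I^2[Q_j]_I+\cO(a^2/S)\,.
\]
The second sum contributes a gradient. For the third, we use $\nabla\Psi_k=\Id+\cO(1/S)$ and $\nabla(A_I^2)=\cO(a^2/L)=\cO(a^2\lambda/S)$ to obtain
\[
A_I^2[Q_j^{il}]_I=\lambda^{-1}\partial_m\big(A_I^2[\Omega_j^{ilm}]_I\big)+\cO(a^2/S)\,.
\]
The first term on the right has zero divergence, because $\Omega_j^{ilm}$ is antisymmetric in $(l,m)$.

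Let $B$ be the sum of all the terms of class $\cO(a^2/S)$. Each of them is a sum over $I$ of expressions that contain a factor $c_I$ and are supported in $|t-k\tau|\le\tau$. This proves the last claim.
\end{proof}

By~\eqref{amplitudes} and $\sum_{k,n}f_k^2\chi_n(\Psi_k)^2=1$,
\begin{gather*}
R+\sum_IA_I^2\Pi_j=R^{\rm fr}+\sum_kf_k^2\rho_k\,\Id\,,\\
R^{\rm fr}:=\sum_{k,n}f_k^2\,\chi_n(\Psi_k)^2\,\big(R-R(k\tau,n)\big)\,.
\end{gather*}
The matrix $R^{\rm fr}$ is symmetric and traceless. We define
\begin{equation}\label{newR}
R_{q+1}:=R^{\rm fr}+\cR\Div B+\cR\mathcal F\,.
\end{equation}
By \eqref{neweq} and Lemma~\ref{L.B}, $(v_{q+1},p-p',R_{q+1})$ is a subsolution.

\begin{lemma}\label{L.stress}
For large $\lambda_0$, the stress $R_{q+1}$ satisfies \eqref{H3} and~\eqref{H4}.
\end{lemma}

\begin{proof}
Put $|||u|||:=\norm u_0+\lambda^{-1}\norm{\nabla u}_0+(a\lambda)^{-1}\norm{D_tu}_0$. We estimate the three terms of~\eqref{newR} in this norm.

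By \eqref{H3}, \eqref{H4} and Lemma~\ref{L.vc}, $\norm{\nabla R}_0\le a^2\lambda_q$ and $\norm{D_tR}_0\lesssim a^2G$. On the support of $f_k\chi_n(\Psi_k)$ we follow the flow of $\bar v$ to time $k\tau$ and then move to the point $n$. This gives
\[
|R-R(k\tau,n)|\lesssim a^2G\tau+a^2\lambda_qL\lesssim a^2/S\,,
\]
by~\eqref{param}. The cutoffs are $\cO(1)$. Since $\lambda_q\le\lambda/S$ and $G\le a\lambda/S$, we conclude that $|||R^{\rm fr}|||\lesssim a^2/S$.

Lemmas~\ref{L.vc} and~\ref{L.w} give $\norm{\mathcal F}_0+\norm{D\mathcal F}_0\lesssim\lambda^{-2}$. As $\cR$ is bounded on $C^0$ and commutes with derivatives, $|||\cR\mathcal F|||\lesssim\lambda^{-2}\le a^2/S$.

Let $\theta:=\sigma/(4b)$. By interpolation, the spatial H\"older norms of $B$ satisfy
\[
\norm B_{C^\theta}+\lambda^{-1}\norm{\nabla B}_{C^\theta}+(a\lambda)^{-1}\norm{D_tB}_{C^\theta}\lesssim\lambda^\theta a^2/S
\]
uniformly in time. Also $\norm{\bar v}_{C^{1+\theta}}\lesssim G\lambda^\theta\le a\lambda^{1+\theta}$. Writing
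\[
D_t\cR\Div B=\cR\Div D_tB+[\bar v\cdot\nabla,\cR\Div]B
\]
and using Lemma~\ref{L.antidiv}, we obtain $|||\cR\Div B|||\lesssim\lambda^{2\theta}a^2/S$.

Altogether, $|||R_{q+1}|||\lesssim\delta_{q+2}\lambda_q^{-\sigma/2}$. Since $\norm{v_{q+1}-\bar v}_0\lesssim a$, the same bound holds with $\partial_t+v_{q+1}\cdot\nabla$ in place of $D_t$. The factor $\lambda_q^{-\sigma/2}$ absorbs the constants.
\end{proof}

\section{Proof of Proposition \ref{P.step}}\label{S.step}

The hypotheses \eqref{H1}--\eqref{H4} and the estimate in (a) have been proved in Lemmas~\ref{L.velocity} and~\ref{L.stress}. Item (b) follows from Lemma~\ref{L.phi}, with the constant absorbed by a factor $\lambda_q^\sigma$. Periodicity is preserved by the construction, thanks to Lemma~\ref{L.shifts}.

\subsection{The energy gap}

Call a time $t$ \emph{active} if $\rho_k>0$ for some $k$ with $|t-k\tau|\le\tau$. Recall that $a^2/S=\delta_{q+2}\lambda_q^{-\sigma}$.

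If $t$ is active, Lemma~\ref{L.energy} gives $H(t)\ge\frac34\delta_{q+2}-O(a^2/S)$. Hence $H(t)>0$ and
\[
\tfrac12\delta_{q+2}\le H_{q+1}(t)\le\delta_{q+2}\,.
\]

If $t$ is not active, then $\phi=\id$, $w=0$ and $v_{q+1}=v$ in a neighborhood of $t$. So $\mathcal F(t)=B(t)=0$. At the times $k\tau$ with $|t-k\tau|\le\tau$, and by Lemma~\ref{L.energy} also at time $t$, we have $H\le\delta_{q+2}<\kappa\delta_{q+1}$. By~\eqref{H5}, $R$ vanishes at all these times, so $R^{\rm fr}(t)=0$. Therefore
\[
R_{q+1}(t)=0\,,\qquad0\le H_{q+1}(t)=H(t)\le\delta_{q+2}\,.
\]
Since $\kappa\le\frac12$, these two cases prove \eqref{H5} for $q+1$ and the rest of (a).

\subsection{Shadowing}

Let $\gamma$ be an $\eta$-trajectory of $v_{q+1}$, and let $\tilde\gamma(t):=\pi(t,\gamma(t))$ with $\pi$ as in Lemma~\ref{L.collapse}. Then $|\tilde\gamma-\gamma|\lesssim\lambda^{-1}$. Using \eqref{decomp} and $\nabla\pi\,w=0$,
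\[
\dot{\tilde\gamma}=D_t\pi+\nabla\pi\,(\dot\gamma-\bar v)=\bar v-D_t\xi+\nabla\pi\,\big(v_c+\dot\gamma-v_{q+1}\big)\,,
\]
where all the fields are evaluated at $(t,\gamma(t))$. It follows that
\begin{align*}
|\dot{\tilde\gamma}-v(t,\tilde\gamma)|&\lesssim\eta+\norm{D_t\xi}_0+\norm{v_c}_0+\norm{v-\bar v}_0+G\norm\xi_0\\
&\lesssim\eta+(\lambda\tau)^{-1}\,.
\end{align*}
Since $(\lambda\tau)^{-1}\lesssim a/S\le\delta_{q+2}\delta_{q+1}^{-1/2}$, this proves (c). \qed

\section{Proof of Theorem \ref{T.main}}\label{S.main}

We apply Proposition~\ref{P.step} repeatedly, starting from $(v_0,p_0,R_0)$. From now on, constants may depend on $\lambda_0$ but not on $q$, unless stated otherwise.

By (a), \eqref{H2} and interpolation,
\[
\norm{v_{q+1}-v_q}_{C^\alpha(\RR\times\TT^3)}\le C\lambda_{q+1}^{\alpha-\beta}\,.
\]
So $v_q$ converges in $C^\alpha$ to a field $v$. Since $R_q\to0$ and $H_q\to0$ uniformly, $v$ is a weak solution with energy $e$. If $H_0(t)=0$, then (a) shows inductively that $v_q(t)=v_0(t)$ for all $q$. This proves (i). If $v_0$ and $e$ are periodic, so are all the $v_q$, and hence $v$.

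Let $\Phi_q:=\phi_q\circ\dots\circ\phi_1$. Since $\prod_{i<q}\lambda_i\le\lambda_q^2$, item (b) gives
\[
\norm{\nabla\Phi_q^{\pm1}}_0\le\lambda_q^{4\sigma}\,\delta_1/\delta_{q+1}\le\Lambda_q:=\lambda_q^{4\sigma+2\beta b}\,.
\]
Moreover,
\[
\norm{\Phi_{q+1}-\Phi_q}_0\le C\lambda_{q+1}^{-1}\,,\qquad\|\Phi_{q+1}^{-1}-\Phi_q^{-1}\|_0\le C\Lambda_q\lambda_{q+1}^{-1}\,,
\]
where $C$ does not depend on $\lambda_0$. By interpolation, the spatial $C^{1/2}$ norms of these differences are at most $C(\Lambda_q\Lambda_{q+1}/\lambda_{q+1})^{1/2}$. By \eqref{exponents} and $b<2$,
\[
(4\sigma+2\beta b)(1+b)<\beta b(2b-1)(b+1)\le\beta b(4b+1)<b\,.
\]
So $\Lambda_q\Lambda_{q+1}/\lambda_{q+1}$ is a fixed negative power of $\lambda_q$. Hence $\Phi_q$ and $\Phi_q^{-1}$ converge in $C^{1/2}$, uniformly in time, and their limits $\Phi$ and $\Phi^{-1}$ are inverse to each other. They preserve volume and equal the identity at integer times. Also $\norm{\Phi-\id}_0\le C\sum_{q\ge1}\lambda_q^{-1}<\epsilon$ for large $\lambda_0$. This proves (ii).

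It remains to prove (iii). If $\gamma_0$ is a trajectory of $v_0$, then $\Phi_q(t,\gamma_0(t))$ is a trajectory of $v_q$ by~\eqref{conj}. Passing to the limit in the integral form of~\eqref{ODE}, we see that $\Phi(t,\gamma_0(t))$ is a trajectory of $v$.

Conversely, let $\gamma$ be any trajectory of $v$ and fix $q$. Since $\norm{v-v_{q+2}}_0\le C\delta_{q+3}^{1/2}$, the curve $\gamma$ is a $C\delta_{q+3}^{1/2}$-trajectory of $v_{q+2}$. We apply (c) twice, first at step $q+1$ and then at step $q$. This gives a curve $\gamma_q$ with $|\gamma_q-\gamma|\le C\lambda_{q+1}^{-1}$ that is an $\eta_q$-trajectory of $v_q$, where
\[
\eta_q=C\big(\delta_{q+3}^{1/2}+\delta_{q+3}\delta_{q+2}^{-1/2}+\delta_{q+2}\delta_{q+1}^{-1/2}\big)\le C'\lambda_q^{\beta b-2\beta b^2}\,.
\]
Here the last of the three terms dominates, because $\delta_{q+1}\delta_{q+3}\le\delta_{q+2}^2$.

Let $\hat\gamma_q(t):=\Phi_q^{-1}(t,\gamma_q(t))$. By~\eqref{conj},
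\[
\dot{\hat\gamma}_q-v_0(t,\hat\gamma_q)=\nabla\Phi_q^{-1}(t,\gamma_q)\,\big(\dot\gamma_q-v_q(t,\gamma_q)\big)\,.
\]
By the second condition in~\eqref{exponents}, the right-hand side is bounded by
\[
\Lambda_q\eta_q\le C\lambda_q^{4\sigma-\beta b(2b-3)}\longrightarrow0\,.
\]
On the other hand,
\[
|\hat\gamma_q(t)-\Phi^{-1}(t,\gamma(t))|\le C\Lambda_q\lambda_{q+1}^{-1}+\|\Phi_q^{-1}-\Phi^{-1}\|_0\longrightarrow0
\]
uniformly in $t$. Therefore $\Phi^{-1}(t,\gamma(t))$ is a trajectory of $v_0$.

Since $v_0$ is smooth and each $\Phi_t$ is a bijection, $v$ has unique trajectories. As $\Phi_0=\id$, its flow is $\Phi_t\circ X^0_t$. \qed

\section{Proof of Theorems \ref{T.twopoint} and \ref{T.dissipation}}\label{S.appl}

We will use the fact that uniqueness implies stability.

\begin{lemma}\label{L.stability}
Let $v$ be continuous on $[0,T]\times\TT^3$, with unique trajectories. For every $\epsilon>0$ there is $\delta>0$ such that any continuous curve with
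\[
\sup_t\Big|\gamma(t)-\gamma(0)-\int_0^tv(s,\gamma(s))\,ds\Big|<\delta
\]
satisfies $\sup_t|\gamma(t)-X_t(\gamma(0))|<\epsilon$. The same holds backwards in time.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $\gamma_i$ with $\delta\to0$. By the Arzel\`a--Ascoli theorem, along a subsequence both $\gamma_i$ and $X_t(\gamma_i(0))$ converge uniformly. The limits are distinct trajectories with the same initial point, a contradiction.
\end{proof}

In particular, if such a field is divergence-free, its flow is the uniform limit of the flows of its mollifications, so it preserves volume.

\begin{proof}[Proof of Theorem~\ref{T.twopoint}]
The conditions in (ii) are necessary. Testing with constant fields shows that $m:=\int v$ is conserved. The time derivative of the mean displacement of $X_t$ is $\int v(t,X_t)=m$, so $\mu(X_1)=m$ modulo $\ZZ^3$.

For the converse, note that $\mu$ is a group homomorphism. Write $\mathsf T_y$ for the translation by $y$. Suppose that $g'\in\SDiff_0(\TT^3)$ and $\mu(g')=0$. Take a smooth path $g_t$, $\frac14\le t\le\frac34$, of volume-preserving diffeomorphisms from $\id$ to $g'$ that is constant near the endpoints. The path $\mathsf T_{-\mu(g_t)}\circ g_t$ has the same endpoints and zero mean displacement. Hence $g'$ is generated by a smooth divergence-free field $u'$ with zero mean, supported in $\frac14<t<\frac34$.

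Now let $u^0,u^1$ have mean $m$, with $m=\mu(g)$ modulo $\ZZ^3$. For $i=0,1$, let $\tilde u^i$ be the smooth local solution of the Euler equations with $\tilde u^i(i)=u^i$~\cite{EM}. Let $\eta_i$ be a time cutoff that equals $1$ near $i$ and is supported in a small enough subinterval of $(i-\frac14,i+\frac14)$. The field
\[
u:=m+\eta_0(\tilde u^0-m)+\eta_1(\tilde u^1-m)
\]
has mean $m$. Its flow $Z_{t,s}$ from time $s$ to time $t$ thus satisfies $\mu(Z_{t,s})=(t-s)m$. Consequently
\[
g':=\mathsf T_{-3m/4}\circ Z_{3/4,1}\circ g\circ Z_{0,1/4}\circ\mathsf T_{m/4}
\]
has $\mu(g')=0$. With $u'$ as above, set
\[
v_0(t,x):=u(t,x)+u'(t,x-tm)\,.
\]
This field has mean $m$ and solves the Euler equations near $t=0$ and $t=1$. Its time-one map is
\[
Z_{1,3/4}\circ\mathsf T_{3m/4}\circ g'\circ\mathsf T_{-m/4}\circ Z_{1/4,0}=g\,.
\]
We apply Theorem~\ref{T.main} with $e:=\int|v_0|^2+E\eta$. Here $\eta$ is a smooth function with values in $[0,1]$ that vanishes at $0$ and $1$ and equals $1$ outside small neighborhoods of these times. The resulting solution has $v(0)=u^0$, $v(1)=u^1$ and $X_1=X_1^0=g$. This proves (ii).

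For (i), take $u^0=u^1=m$, where $m\in\RR^3$ represents $\mu(g)$. Then $v_0=m$ near $t=0$ and $t=1$, so the restriction of $v_0$ to $[0,1]$ extends to a smooth $1$-periodic field. Apply Theorem~\ref{T.main} to this field, with $e$ a large constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.dissipation}]
Extend $e$ to a nonnegative, compactly supported $C^1$ function, and apply Theorem~\ref{T.main} with $v_0=0$.

For (i), note that
\[
\sup_t\Big|Z(t)-x-\int_0^tv(s,Z(s))\,ds\Big|\le T\norm{v^\nu-v}_0+\sqrt{2\nu}\,\sup_t|W(t)|\,.
\]
The right-hand side tends to zero in probability, so Lemma~\ref{L.stability} applies.

For (ii), suppose first that $\theta_0$ is continuous. By the Feynman--Kac formula, $\theta^\nu(t,x)$ is the expectation of $\theta_0$ at the endpoint of the diffusion run backwards from $(t,x)$. The backward version of (i) shows that $\theta^\nu(t)\to\theta_0\circ X_t^{-1}$ pointwise and boundedly, hence in $L^2$. The same convergence holds for all $\theta_0\in L^2$ by density, since the solution operators are contractions of $L^2$. As $X_T$ preserves volume,
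\[
2\nu\int_0^T\!\!\int|\nabla\theta^\nu|^2=\norm{\theta_0}_{L^2}^2-\norm{\theta^\nu(T)}_{L^2}^2\longrightarrow0\,.
\]

For (iii), after adding a constant we may assume that $\theta\ge0$. The superposition principle \cite[Theorem~8.2.1]{AGS} states that a nonnegative solution of the continuity equation with a bounded velocity field is the family of time marginals of a measure concentrated on trajectories. Since trajectories are unique, $\theta(t)\,dx$ is the pushforward of $\theta_0\,dx$ by $X_t$.
\end{proof}

\appendix
\section{Some auxiliary results}

\begin{lemma}\label{L.geom}
There is $c_0>0$ such that, for every $\rho\ge0$ and every symmetric matrix $R$ with $|R|\le c_0\rho$, we can write $\rho\,\Id-R=\sum_{j=1}^6c_j^2\Pi_j$ with $c_j^2\le\rho$.
\end{lemma}

\begin{proof}
The matrices $\zeta_j\otimes\zeta_j$ form a basis of the symmetric matrices, and their sum is $2\,\Id$. The map $A\mapsto(\tr A)\Id-A$ is invertible and sends them to the $\Pi_j$. So the $\Pi_j$ also form a basis, and $\Id=\frac14\sum_j\Pi_j$. The coordinates of any matrix close to $\Id$ therefore lie in $[0,1]$.
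\end{proof}

\begin{lemma}\label{L.profile}
There is $F\in C_c^\infty((-1,1))$ such that $F(0)=0$ and $f:=F'$ satisfies $\sum_{k\in\ZZ}f(s-k)^2=1$ for all $s$.
\end{lemma}

\begin{proof}
Let $\varpi:[0,1]\to\RR$ be a smooth staircase with consecutive plateaus at the values $0$, $\frac\pi2$, $\pi$, $\frac{3\pi}2$, $\frac{5\pi}2$, joined by fixed ramps of total length $\frac1{10}$. The ramps contribute at most $\frac1{10}$ to $|\int_0^1e^{i\varpi}|$. We can therefore choose positive lengths for the plateaus so that $\int_0^1e^{i\varpi}=0$.

For $s\in[0,1]$, set $f(s):=\cos\varpi(s)$ and $f(s-1):=\sin\varpi(s)$, and let $f:=0$ outside $[-1,1]$. Then $f$ is smooth and vanishes near $\pm1$. Its integrals over $[-1,0]$ and $[0,1]$ are zero, so $F(s):=\int_{-1}^sf$ has the required properties.
\end{proof}

The following estimates are standard; see \cite{CET} and \cite[Appendices~A and~B]{BDSV}.

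\begin{lemma}\label{L.standard}
Let $u_\ell$ denote the mollification of $u$ at scale $\ell$ with a fixed smooth compactly supported kernel of integral $1$. For $N\ge0$,
\[
\norm{D^N\big((uu')_\ell-u_\ell u'_\ell\big)}_0\lesssim\ell^{2-N}\norm{Du}_0\norm{Du'}_0\,.
\]
Let $\Psi$ be the inverse of the flow of a smooth field $u$ starting at time $t_0$. If $|t-t_0|\sup_s\norm{u(s)}_{C^1}\le1$, then for $N\ge0$
\[
|\nabla^N(\nabla\Psi(t)-\Id)|\lesssim|t-t_0|\,\norm{\nabla^{N+1}u}_0\,.
\]
\end{lemma}

The operator in the last lemma was introduced in~\cite{DLS}. The estimates are in \cite[Appendices~C and~D]{BDSV}.

\begin{lemma}\label{L.antidiv}
There is a Fourier multiplier $\cR$ of order $-1$ on $\TT^3$, bounded on $C^0$, that maps vector fields to symmetric traceless matrix fields and satisfies $\Div\cR u=u-\int u$. For $\theta\in(0,1)$, every matrix field $B$ and every vector field $u$,
\[
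\norm{\cR\Div B}_{C^\theta}\lesssim\norm B_{C^\theta}\,,\qquad\norm{[u\cdot\nabla,\cR\Div]B}_{C^\theta}\lesssim\norm u_{C^{1+\theta}}\norm B_{C^\theta}\,.
\]
\end{lemma}

\end{document}
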